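# Rumour spreading cannot be both fast and cheap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Flooding spreads a rumour in time equal to the diameter $D$, but uses every edge. Gossip makes one call per node per round, but can be slow. We prove that no algorithm combines the two advantages, even if nodes know their neighbours' identifiers and share randomness.

On $n$-node graphs of constant diameter, broadcast in polylogarithmic time with polylogarithmic-size messages needs $\widetilde\Omega(n^{3/2})$ messages. Every gossip protocol with such messages needs $\widetilde\Omega(n^{1/15})$ rounds, even on graphs where asynchronous push&pull takes time $O(\log n)$. Computing a breadth-first search tree or a maximal matching needs $\widetilde\Omega(n^{3/2})$ such messages in any polynomial number of rounds. The main tool is an entropy argument that handles arbitrary interaction when each edge is known to both endpoints.

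## 1. Introduction

Angel, Mehrabian and Peres [AMP] showed that synchronous push&pull is slower than asynchronous push&pull by a factor of at most $\widetilde O(n^{1/3})$, and that the string of diamonds nearly attains this factor. That graph is slow for a simple reason: its diameter is large. Behind their comparison lies a more basic question. *Is the diameter the only obstacle to lightweight synchronous rumour spreading, if we may design the protocol freely?* We show that it is not.

### Model

We use the standard synchronous $\mathrm{KT}_1$ model. The nodes have distinct identifiers (IDs) $1,\dots,n$. Each node knows $n$, its own ID and the IDs of its neighbours. Nodes share unlimited randomness and have unlimited computing power. In each round, a node may send each neighbour a message of at most $B$ bits, where $B\ge\log n$. The case $B=O(\log n)$ is called $\mathrm{KT}_1$ CONGEST.

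In *broadcast*, a source holds one bit, the rumour, and every node must output it. In a *gossip* protocol, each node calls at most one neighbour of its choice per round, and each call carries at most $B$ bits in each direction. A node may answer any number of calls.

### Previous results

**Gossip.** With unbounded messages, $O(D+\operatorname{polylog} n)$ rounds suffice on every graph, by Censor-Hillel, Haeupler, Kelner and Maymounkov [CHKM]; see also Haeupler [Hae]. With polylogarithmic messages, Ghaffari and Kuhn [GK] obtained $\widetilde O(\sqrt{nD})$ rounds. Dufoulon, Moses and Pandurangan [DMP] recently improved this to $\widetilde O(D+\sqrt n)$ and conjectured that their bound is optimal. To my knowledge, no polynomial lower bound was known on graphs of small diameter.

**Message complexity.** Awerbuch, Goldreich, Peleg and Vainish [AGPV] proved that broadcast needs $\Omega(|E|)$ messages if IDs may only be compared. This is false for general algorithms: King, Kutten and Thorup [KKT15] achieved $\widetilde O(n)$ messages in $\widetilde O(n)$ rounds by hashing IDs, in the manner of graph sketches [AGM]. Intermediate trade-offs appear in [GK, GP] and, most recently, [IKM].

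Dufoulon, Pandurangan, Robinson and Scquizzato [DPRS] single out two open questions in $\mathrm{KT}_1$ CONGEST:

1. Can broadcast be done in $\widetilde O(D)$ rounds with $\widetilde O(n)$ messages?
2. Can a breadth-first search (BFS) tree be built with $\widetilde O(n)$ messages in polynomial time?

On the first, they note that no lower bound is known on either measure when the other is optimal. Superlinear message bounds against general algorithms were known for other tasks, such as constructing spanners [Rob] and exact graph optimisation [DPPPR]. For maximal matching, the known superlinear bound applies only to comparison-based algorithms (see [DPRS]).

### New results

Let $\mathcal G_n$ be the class of $n$-node graphs of diameter at most $15$ on which asynchronous push&pull has expected spread time at most $C_0\log n$ from every vertex. Here $C_0$ is a sufficiently large absolute constant.

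**Theorem 1.** There is an absolute constant $c>0$ with the following property. Suppose that, on every graph in $\mathcal G_n$, an algorithm solves broadcast within $\tau$ rounds with probability at least $2/3$, and sends at most $M$ messages in expectation. Then
$$M+n\ \ge\ \frac{c\,n^{3/2}}{\tau^{13/2}\,B^{5/2}\,\log^{3/2}n}.$$

A gossip protocol with $\tau$ rounds is an algorithm with $2\tau$ rounds and at most $2n\tau$ messages. This gives:

**Corollary 2.** Every gossip protocol that solves broadcast on $\mathcal G_n$ with probability at least $2/3$ needs
$$\Omega\!\left(\frac{n^{1/15}}{B^{1/3}\log^{1/5}n}\right)$$
rounds.

Thus the polynomial advantage of asynchronous push&pull persists at constant diameter, and against every synchronous gossip protocol with small messages. It also follows that the running times of [CHKM, Hae] require messages of polynomial size.

**Theorem 3.** In $\mathrm{KT}_1$ CONGEST, any algorithm that runs for $n^{O(1)}$ rounds and computes a BFS tree with probability at least $2/3$ sends $\Omega(n^{3/2}/\log n)$ messages in expectation on some graph of constant diameter. The same holds for maximal matching. (Each node outputs its parent or its partner.)

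Theorems 1 and 3 answer both questions above in the negative. Corollary 2 gives a polynomial bound, but does not reach the exponent $1/2$ conjectured in [DMP].

### Method and credits

Section 4 shows that a matching can be hidden between two dense random graphs so that cheap algorithms find only a small fraction of its edges. The difficulty is that both endpoints know each edge, a well-known obstacle to lower bounds (see [AKZ]). We overcome it by discarding the constraints that the transcript places on a small random set of vertices. After that, we can insert many new hidden edges without much reducing the likelihood of the transcript.

The sampling lemma behind this step is an entropy analogue of the lemma of Karger, Klein and Tarjan [KKT95]. One of its two uses plays the role of Razborov's disjointness lemma [Raz].

Section 5 arranges hidden matchings around a ring and adds a few chords. Since few matching edges are found, little information passes between the odd and even positions of the ring. The Gap-$\ell_\infty$ argument of Bar-Yossef, Jayram, Kumar and Sivakumar [BJKS] then shows that no chord is found. Chains of dense clusters with a hidden chord were previously studied as hard instances for linear sketches [FKN, AKY].

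## 2. Conventions

Logarithms are natural, and all random variables in the entropy arguments take finitely many values. We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy. The expected divergence of the conditional law of $Y$ given $W$ from a fixed law $\mu$ satisfies
$$\mathrm{KL}(Y\mid W\,\|\,\mu)=\mathrm{KL}(Y\,\|\,\mu)+I(Y;W)\le \mathrm{KL}(Y\,\|\,\mu)+H(W).\tag{1}$$

When $\mu$ is uniform on a cube, we call this quantity the *deficiency* $\operatorname{def}(Y\mid W)$. Further conditioning can only increase the deficiency. The deficiencies of disjoint blocks of coordinates sum to at most that of the whole vector.

We also use the chain rule, Pinsker's inequality, and the variational inequality
$$\mathbb E_\nu f\le \mathrm{KL}(\nu\,\|\,\mu)+\log\mathbb E_\mu e^f.\tag{2}$$

We regard a node's behaviour as defined for every neighbour set and every history of received messages, extending it arbitrarily where necessary. Every run is stopped after $\tau$ rounds, so it sends at most $\tau n^2$ messages.

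## 3. A sampling lemma

Let $\mathcal I$ be a finite set, $A\subseteq\{0,1\}^{\mathcal I}$, $y\in\{0,1\}^{\mathcal I}$ and $S\subseteq\mathcal I$. Define the *section*
$$A[y,S]=\{z\in A:\ z=y\text{ outside }S\}.$$
For $i\in\mathcal I$, let $n_b$ be the number of $z\in A[y,S\cup\{i\}]$ with $z_i=b$. The *bias* of coordinate $i$ is
$$\beta_i(A,y,S)=\frac{|n_1-n_0|}{n_1+n_0},$$
taken to be $0$ if $n_0=n_1=0$.

Call a law $\mu$ on pairs $(y,S)$ *$\varepsilon$-free* if the pairs $(y_i,\mathbf 1_{i\in S})$ are independent over $i$, and
$$\mu(i\in S,\ y_i=0)=\mu(i\in S,\ y_i=1)=\varepsilon/2\quad\text{for all }i.$$

**Lemma 4.** Let $(A,Y,S)$ be random, with $Y\in A$ always. Given these, let $S'$ be a uniformly random subset of $S$. For every $\varepsilon$-free law $\mu$,
$$\mathbb E\sum_{i\notin S'}\beta_i(A,Y,S')^2\le\frac{24}{\varepsilon}\,\mathrm{KL}\big((Y,S)\mid A\,\|\,\mu\big).$$

*Proof.* By conditioning, we may assume that $A$ is fixed. Write $\kappa$ for the divergence and $\beta_i=\beta_i(A,Y,S')$. Extend $\mu$ by sampling $S'$ in the same way. This does not change $\kappa$.

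Condition on $S'$ and on $Y$ outside $S'$. Under $\mu$, the remaining coordinates of $Y$ are uniform. Under the actual law, $Y$ lies in $A[Y,S']$. Hence the chain rule gives
$$\kappa\ge\mathbb E\log\frac{2^{|S'|}}{|A[Y,S']|}\ge\frac12\,\mathbb E\sum_{i\in S'}\beta_i^2 .$$
For the second inequality, the logarithm is the deficiency of a uniform element of the section. It is at least the sum of the deficiencies of the single coordinates, and Pinsker's inequality bounds each of these below by $\beta_i^2/2$.

Next, $\beta_i$ depends on $S'$ only through $S'\setminus\{i\}$. For $i\in S$, it is therefore independent of the fair coin that decides whether $i\in S'$. Thus
$$\mathbb E\sum_{i\in S\setminus S'}\beta_i^2=\mathbb E\sum_{i\in S'}\beta_i^2\le2\kappa.$$

Finally, under $\mu$ and given $(Y,S')$, the events $\{i\in S\}$ for $i\notin S'$ are independent, each with probability at least $\varepsilon/4$. Since $1-e^{-t}\ge t/2$ on $[0,1]$,
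$$\mathbb E_\mu\exp\Big(\frac\varepsilon8\sum_{i\notin S'}\beta_i^2-\sum_{i\in S\setminus S'}\beta_i^2\Big)\le1 .$$
By (2), $\frac\varepsilon8\,\mathbb E\sum_{i\notin S'}\beta_i^2\le\kappa+2\kappa$. ∎

## 4. Hiding a matching

### 4.1 The gadget

Let $k\ge3$, $s\ge0$ and $m$ be integers with
$$2s+k/4\le m\le7k.$$
Fix a set $V$ of $N=2k+2m\le16k$ IDs. Partition it uniformly at random into two sets of *hubs* $\mathcal H_1,\mathcal H_2$, each of size $k$, and two sets of *clients* $\mathcal U_1,\mathcal U_2$, each of size $m$. Let the *side information* $\Lambda$ be any random variable that determines this partition. Given $\Lambda$, choose independently:

- a uniformly random matching $Z$ of size $s$ between $\mathcal U_1$ and $\mathcal U_2$;
- a fair bit $X_{uh}$ for each $(u,h)\in(\mathcal U_1\times\mathcal H_1)\cup(\mathcal U_2\times\mathcal H_2)$.

The edges of the *gadget* are those of $Z$ and the pairs $uh$ with $X_{uh}=1$.

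The *view* of a hub $h\in\mathcal H_i$ is its column $X_h\in\{0,1\}^{\mathcal U_i}$. The view of a client $u$ is the indicator vector $X_u+Z_u\in\{0,1\}^V$ of its neighbour set. Here $X_u$ is its row, padded with zeros, and $Z_u$ indicates its partner, if it has one. A client's view does not say which neighbours are hubs.

A *protocol* specifies, for each value of $\Lambda$, a set of *transcripts* $\pi$. Each transcript comes with:

- a nonempty set $A_u(\pi)\subseteq\{0,1\}^V$ for every client $u$;
- a nonempty set $Q_h(\pi)\subseteq\{0,1\}^{\mathcal U_i}$ for every hub $h\in\mathcal H_i$;
- a set $F(\pi)$ of reported pairs.

The boxes $\prod_uA_u(\pi)\times\prod_hQ_h(\pi)$ must be pairwise disjoint. The actual views must always lie in one of them, and we call its transcript $\Pi$. We require $F(\Pi)\subseteq Z$.

For $w\in V$, let $\mathbf A_w$ equal $A_w(\Pi)$ if $w$ is a client, and a blank symbol otherwise. Let $q_w$ be the law of $\mathbf A_w$. The protocol has *cost at most $T$* if
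$$H(\Pi\mid\Lambda)\le kT\qquad\text{and}\qquad\sum_{w\in V}H(\mathbf A_w)\le kT .\tag{3}$$
The second condition is not conditioned on $\Lambda$. It expresses that a typical client is told little.

**Theorem 5.** Let $T\ge\log k$ and $\delta=\min\{1,(T^2/k)^{1/3}\}$. Every protocol of cost at most $T$ satisfies
$$\mathbb E|F(\Pi)|=O\big(k\,\delta\log(2/\delta)\big).$$

### 4.2 Proof of Theorem 5 from an insertion lemma

We may assume $\delta<1$ and $s\ge1$. Put $\varepsilon=\delta/T$, so that
$$\varepsilon T=\delta,\qquad T/(\varepsilon k)=\delta^2.\tag{4}$$

Given $(\Lambda,Z,X)$, make two independent random choices.

- Put each client in a set $R$ independently with probability $\varepsilon$.
- For $t=1,\dots,s$, choose $e_t\in\mathcal U_1\times\mathcal U_2$ uniformly among the pairs disjoint from all edges of $Z$ and from $e_1,\dots,e_{t-1}$. At least $k/4$ clients are available on each side at every step.

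For a transcript $\pi$ and a matching $W$, let $p(\pi,W)$ be the probability that a uniformly random array $Y$, indexed like $X$, satisfies
$$Y_h\in Q_h(\pi)\ \text{ for all hubs }h,\qquad Y_u+W_u\in A_u(\pi)\ \text{ for all clients }u\notin R.\tag{5}$$
The dependence on $\Lambda$ and $R$ is implicit. Since the constraints of the clients in $R$ have been dropped,
$$p(\pi,Z)\ge\mathbb P(\Pi=\pi\mid\Lambda,Z).\tag{6}$$

We now try to insert the edges $e_t$ while keeping the transcript fixed. Start from $W_0=Z$, and let
$$\rho_t=\frac{p(\Pi,W_{t-1}\cup\{e_t\})}{p(\Pi,W_{t-1})}.$$
If $\rho_t\ge1/2$, set $W_t=W_{t-1}\cup\{e_t\}$. Otherwise *reject* $e_t$ and set $W_t=W_{t-1}$. All denominators are positive. By (3) and (6),
$$\mathbb E\log\frac1{p(\Pi,W_t)}\le kT+s\log2\le4kT\qquad(0\le t\le s).\tag{7}$$

**Lemma 6 (insertion).** For every $t$, we have $\mathbb E(1-\rho_t)_+=O(\delta)$.

We prove this in §4.3 and first deduce the theorem. Let $Z^*=Z\cup\{e_1,\dots,e_s\}$, and let $J$ be the set of rejected edges, so that $W_s=Z^*\setminus J$. Put $\Theta=(\Lambda,Z^*,R)$. We bound $I(Z;\Pi\mid\Theta)$ from both sides.

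*Lower bound.* Given $\Theta$, the matching $Z$ is a uniformly random $s$-subset of the $2s$ edges of $Z^*$. At most a fraction $2^{-f}$ of these subsets contain a given set of $f$ edges. Since $F(\Pi)\subseteq Z$,
$$I(Z;\Pi\mid\Theta)\ge(\log2)\,\mathbb E|F(\Pi)|.\tag{8}$$

*Upper bound.* For $\rho\ge1/2$ we have $\log(1/\rho)\le2(1-\rho)_+$. Also, $\mathbb P(\rho_t<1/2)\le2\,\mathbb E(1-\rho_t)_+$. So Lemma 6 gives $\mathbb E|J|=O(s\delta)$ and
$$\mathbb E\log\frac{p(\Pi,Z)}{p(\Pi,W_s)}=O(k\delta),\qquad H(J\mid Z^*)=O\big(k\delta\log(2/\delta)\big).\tag{9}$$
The entropy bound follows from subadditivity over the $2s$ edges and concavity of the binary entropy.

For every fixed $\Lambda$, $R$ and $W$,
$$\sum_\pi p(\pi,W)\prod_{u\in R}q_u(A_u(\pi))\le1.$$
To see this, fix $Y$ and prescribe the sets $A_u(\pi)$ for $u\in R$. At most one transcript has these sets and satisfies (5), because two such transcripts would have intersecting boxes. Now sum over the prescribed sets and average over $Y$.

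It follows that
$$r(\pi\mid\Theta)=\sum_{j\subseteq Z^*}\mathbb P(J=j\mid Z^*)\;p(\pi,Z^*\setminus j)\prod_{u\in R}q_u(A_u(\pi))$$
has total mass at most one. Moreover, $\Pi$ is independent of $(Z^*,R)$ given $(\Lambda,Z)$. Nonnegativity of relative entropy gives the first inequality below. For the second, keep only the term $j=J$ and use (6):
$$\begin{aligned}
I(Z;\Pi\mid\Theta)&\le\mathbb E\log\frac{\mathbb P(\Pi\mid\Lambda,Z)}{r(\Pi\mid\Theta)}\\
&\le\mathbb E\log\frac{p(\Pi,Z)}{p(\Pi,W_s)}+H(J\mid Z^*)+\mathbb E\sum_{u\in R}\log\frac1{q_u(\mathbf A_u)}.
\end{aligned}$$
The last term is at most $\varepsilon\sum_wH(\mathbf A_w)\le k\delta$. Together with (8) and (9), this proves Theorem 5. ∎

### 4.3 Proof of Lemma 6

Let $\Omega=(\Lambda,Z,\Pi,R,e_1,\dots,e_{t-1})$. This determines $W=W_{t-1}$. Write $e_t=uv$, with $u\in\mathcal U_1$. Given $\Omega$, the clients $u$ and $v$ are independent, and each is uniform on a set of at least $k/4$ clients unmatched in $W$.

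The constraints (5) on the two sides involve disjoint entries of $Y$. Hence $\rho_t=\rho\rho'$, where $\rho$ is the factor by which $p$ changes when $v$ is added to the view of $u$ alone, and $\rho'$ is defined symmetrically. Since
$$(1-\rho\rho')_+\le(1-\rho)_++(1-\rho')_+,$$
it suffices by symmetry to prove $\mathbb E(1-\rho)_+=O(\delta)$.

Only side 1 matters from now on. Write $\mathcal U=\mathcal U_1$ and $\mathcal H=\mathcal H_1$, and let $R$ stand for $R\cap\mathcal U_1$. Given $\Omega$, and independently of $e_t$, sample the following independently:

- an array $Y\in\{0,1\}^{\mathcal U\times\mathcal H}$, uniform subject to the side-1 constraints in (5) for $(\Pi,W)$;
- a uniformly random subset $R'$ of $R$.

The side-1 constraints have probability at least $p(\Pi,W)$. So (7) gives
$$\operatorname{def}(Y\mid\Omega)\le4kT.\tag{10}$$

**Step 1: the hubs put little bias on row $u$.** For $w\in\mathcal U\setminus R$ and $h\in\mathcal H$, put $b_{wh}=\beta_w(Q_h(\Pi),Y_h,R')$. For $w\in R$, put $b_{wh}=0$.

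Condition on $(\Lambda,\Pi)$. Then $R$ still contains each client independently with probability $\varepsilon$. Apply Lemma 4 to $(Q_h(\Pi),Y_h,R)$, taking for $\mu$ the product of the uniform law and the law of $R$. This law is $\varepsilon$-free, and the divergence from it is the deficiency of $Y_h$ given $R$. Sum over $h$, average over $(\Lambda,\Pi)$ and use (10):
$$\mathbb E\sum_{w,h}b_{wh}^2\le\frac{24}\varepsilon\operatorname{def}(Y\mid\Lambda,\Pi,R)\le\frac{96kT}\varepsilon .$$
Given $(\Omega,Y,R')$, the client $u$ takes each value with probability at most $4/k$. Therefore
$$\mathbb E\sum_hb_{uh}^2=O(T/\varepsilon).\tag{11}$$

**Step 2: select entries that the hubs leave exactly uniform.** Suppose $u\notin R$. Let $\nu_h(a)$ be the fraction of the section $Q_h(\Pi)[Y_h,R'\cup\{u\}]$ whose $u$-coordinate equals $a$. Thus $|\nu_h(1)-\nu_h(0)|=b_{uh}$. Put $A=A_u(\Pi)$ and
$$\sigma_h=\frac{\min\{\nu_h(0),\nu_h(1)\}}{2\,\nu_h(Y_{uh})}.$$
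If $u\in R$, put $A=\{0,1\}^V$ and $\sigma_h=1/2$. In both cases $Y_u\in A$, and
$$|2\sigma_h-1|\le2b_{uh}.\tag{12}$$

Form $S\subseteq\mathcal H$ by including each $h$ independently with probability $\sigma_h$. Let $S'$ be a uniformly random subset of $S$. We claim that
$$(1-\rho)_+\le2\,\mathbb E\big[\beta_v(A,Y_u,S')\mid\Omega,u,v\big].\tag{13}$$

If $u\in R$, then $\rho=1$ and (13) holds. Otherwise fix $\Omega,u,v$. Let $\mathbb P^\circ$ be the law of the same experiment $(Y,R',S,S')$, but with the constraint on row $u$ omitted when sampling $Y$. The actual law is $\mathbb P^\circ(\,\cdot\mid Y_u\in A)$, and
$$\rho=\frac{\mathbb P^\circ(Y_u+\mathbf 1_v\in A)}{\mathbb P^\circ(Y_u\in A)}.$$

Under $\mathbb P^\circ$, condition on $R'$ and on all rows outside $R'\cup\{u\}$. The remaining rows have no row constraints, so the columns are independent. In particular, the entries $Y_{uh}$ are independent, with laws $\nu_h$. By the choice of $\sigma_h$, the event $\{h\in S',\,Y_{uh}=a\}$ has probability $\min\{\nu_h(0),\nu_h(1)\}/4$ for both values of $a$.

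Now condition also on $S'$ and on $Y_u$ outside $S'$. By the previous paragraph, $Y_u$ is then uniform on $S'$. Let $n_0,n_1$ be the counts defining $\beta_v(A,Y_u,S')$. The vector $Y_u$ is zero at $v$, because $v$ is not a hub. So the events $\{Y_u\in A\}$ and $\{Y_u+\mathbf 1_v\in A\}$ have conditional probabilities $2^{-|S'|}n_0$ and $2^{-|S'|}n_1$. Discarding the outcomes with $n_0=0$ from the numerator gives
$$\rho\ \ge\ \mathbb E^\circ\Big[\frac{n_1}{n_0}\,\Big|\,Y_u\in A\Big].$$
Since $n_1/n_0\ge(1-\beta_v)/(1+\beta_v)\ge1-2\beta_v$, this proves (13).

**Step 3: the client is insensitive to a random new neighbour.** We apply Lemma 4 to $(A,Y_u,S)$ with index set $V$, this time without conditioning on $\Lambda$.

Define $\mu$ as follows. Mark each ID independently with probability $k/N$. At a marked ID, let $(y_i,\mathbf 1_{i\in S})$ be uniform on $\{0,1\}^2$. At an unmarked ID, let it be $(0,0)$. This law is $k/(2N)$-free, and $k/(2N)\ge1/32$.

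The set $\mathcal H$ is a uniform $k$-subset of $V$. Its divergence from the law of the marked set is
$$-\log\mathbb P\big(\mathrm{Bin}(N,k/N)=k\big)\le\log(N+1).$$
By the chain rule,
$$\mathrm{KL}\big((Y_u,S)\,\|\,\mu\big)\le\log(N+1)+\operatorname{def}(Y_u\mid\mathcal H)+\operatorname{def}(S\mid\mathcal H,Y_u),$$
where both deficiencies refer to the cube $\{0,1\}^{\mathcal H}$.

The first deficiency is at most
$$\operatorname{def}(Y_u\mid\Omega,u)\le\frac4k\operatorname{def}(Y\mid\Omega)\le16T.$$
For the second, condition further on $(\Omega,u,Y,R')$. A Bernoulli$(\sigma)$ bit has deficiency at most $(2\sigma-1)^2$. So the second deficiency is $O(T/\varepsilon)$, by (11) and (12).

To describe $A$, it suffices to give $u$, whether $u\in R$, and $\mathbf A_u$. Each $\mathbf A_w$ is determined by $\Omega$, and $\mathbb P(u=w\mid\Omega)\le4/k$. Hence (3) gives
$$H(A)\le\log(2N)+\mathbb E\log\frac1{q_u(\mathbf A_u)}\le\log(2N)+4T.$$

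Since $T\ge\log k$, inequality (1) now shows that $\mathrm{KL}((Y_u,S)\mid A\,\|\,\mu)=O(T/\varepsilon)$. By Lemma 4,
$$\mathbb E\sum_{z\in V\setminus S'}\beta_z(A,Y_u,S')^2=O(T/\varepsilon).$$
Given $(\Omega,u,Y,R',S,S')$, the client $v$ is uniform on at least $k/4$ IDs outside $S'$. By (4),
$$\mathbb E\,\beta_v(A,Y_u,S')^2=O\big(T/(\varepsilon k)\big)=O(\delta^2).$$
The lemma follows from (13) and Cauchy–Schwarz. ∎

### 4.4 Network algorithms are protocols

Suppose the gadget lies inside an $n$-node network, with the following two properties.

- The clients have no other neighbours and no additional input. In particular, no client is the source.
- The rest of the network, including all additional inputs, is determined by $\Lambda$.

Consider a deterministic algorithm with $\tau\le n^{O(1)}$ rounds. Call an edge *used* if it carries a message. Let $M_V$ be the sum, over $w\in V$, of the expected number of messages sent or received by $w$.

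**Lemma 7.** There is a protocol of cost at most $T=O(B(1+M_V/k))$, with $T\ge\log k$, that reports exactly the used edges of $Z$.

*Proof.* Let $\Pi$ be the list of all messages, each with its round, sender and receiver. Let $\Pi_w$ be the sublist involving $w$. For each value of $\Lambda$, the transcripts are the possible values of $\Pi$.

Let $A_u(\pi)$, respectively $Q_h(\pi)$, consist of the views on which the node, when fed its incoming messages from $\pi$, sends exactly its outgoing messages from $\pi$. The boxes are disjoint. Indeed, if a tuple of views belongs to the boxes of both $\pi$ and $\pi'$, induction on the rounds shows that $\pi=\pi'$. This argument does not need the views to come from a graph.

A message and its header take $O(B)$ bits, so $\sum_{w\in V}H(\Pi_w)=O(B(k+M_V))$. The list $\Pi$ is determined by $\Lambda$ and $(\Pi_w)_{w\in V}$, since the rest of the network can be simulated from these. The variable $\mathbf A_w$ is determined by $\Pi_w$ and by whether $w$ is a client. These facts give (3). Finally, we may take $T\ge\log k$ because $B\ge\log n$. ∎

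**Proof of Theorem 3.** Take $k=\lfloor(n-1)/16\rfloor$, $m=7k$ and $s=3k$. Add a root adjacent to all of $\mathcal H_1$, and attach any remaining vertices to the root as leaves.

With probability $1-e^{-\Omega(k)}$, any two clients on the same side have a common hub neighbour and every hub has a client neighbour. The graph then has constant diameter. The other outcomes contribute $o(1)$ to the expected number of messages.

In such a graph, each matched client of $\mathcal U_2$ is at distance $3$ from the root, and its partner is its only neighbour at distance $2$. So every BFS tree contains $Z$.

A maximal matching has at most $2k$ edges that meet hubs. So at least $k$ edges of $Z$ have neither endpoint matched to a hub, and maximality forces these edges into the matching.

In either problem, add a final round in which each node sends a message to the neighbour it outputs. At least $(2/3-o(1))k$ edges of $Z$ are then used in expectation. Suppose the algorithm sends at most $M$ messages in expectation. Since $|Z|=3k$, Markov's inequality lets us fix the coins so that, in expectation over the graph, $\Omega(k)$ edges of $Z$ are used and $O(M+n)$ messages are sent.

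Lemma 7 and Theorem 5 now force $\delta=\Omega(1)$. That is, $B(1+M/k)=\Omega(\sqrt k)$. With $B=O(\log n)$, this gives $M=\Omega(n^{3/2}/\log n)$. ∎

## 5. The broadcast lower bound

We now prove Theorem 1. We may assume that $n$ is large and $1\le\tau\le n^{1/13}$, since otherwise the bound is trivial for small $c$. Put
$$L=2\tau+2,\qquad k=\Big\lfloor\frac n{4L}\Big\rfloor,\qquad K=\Big\lfloor\frac{n-3kL-L^3}2\Big\rfloor=\big(\tfrac12+o(1)\big)kL,$$
and
$$T=B(1+M/n),\qquad\delta=(T^2/k)^{1/3}.$$

### 5.1 The graphs

The graph has $L$ *positions*, indexed by $\mathbb Z_L$. Note that $L$ is even.

- Each position has $k$ numbered hubs and $2k$ *spare* clients.
- There are $K$ *links*. Link $e$ is an edge between two further clients of its own. One is placed in an odd position $x_e$ and the other in an even position $y_e$.
- Each client is joined to each hub of its position independently with probability $1/2$.
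- The first hubs of consecutive positions are joined by a *diamond* consisting of $L^2$ disjoint paths of length two. One diamond gets an extra path if this is needed to make the number of vertices $n$.
- IDs are assigned by a uniformly random permutation. The source is the first hub of position $0$.

A link has *type $j$* if it joins positions $j$ and $j+1$. An *ordinary* link is given an independent, uniformly random type.

There are also $2L$ *planted* links, whose positions are fixed. Two of them join each odd position to position $0$, and two join each even position to position $1$.

Let $\mathcal D$ be the distribution in which all the other links are ordinary. For a planted link $e$, let $\mathcal D_e$ be the distribution in which $e$ is made ordinary as well.

**Lemma 8.** Under $\mathcal D$ and under each $\mathcal D_e$, with probability $1-e^{-\Omega(k)}$, every type has at most $3k/4$ ordinary links and the graph belongs to $\mathcal G_n$.

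*Proof.* The first assertion follows from the Chernoff bound, since the mean is $(1/2+o(1))k$. Given this assertion, each position has between $2k$ and $4k$ clients, and all degrees are $O(k)$.

With probability $1-e^{-\Omega(k)}$, the following two properties hold in every position.

(a) Any two clients have a common hub neighbour.

(b) Every set $S$ containing at most half the vertices of the position has at least $k|S|/16$ edges to the rest of that position.

For (b), suppose the position has $m'$ clients and $S$ consists of $a$ hubs and $b$ clients. Then $a+b\le3m'/4$. The number of potential edges leaving $S$ is
$$a(m'-b)+b(k-a)\ge k|S|/4,$$
as one checks separately for $a\le3k/4$ and $a>3k/4$. The Chernoff bound and a union bound over $S$ give (b).

*Diameter.* By (a) and (b), each vertex is within distance $4$ of all the clients of some position. Using a planted link, it is within distance $5$ of a client in position $0$ or $1$. Any two clients in those two positions are within distance $5$. So the diameter is at most $15$. This also holds under $\mathcal D_e$, because planted links come in pairs.

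*Asynchronous time.* Asynchronous push&pull is first passage percolation with independent exponential edge weights of rate $1/\deg(u)+1/\deg(v)$; see [AMP, §3].

Consider a position with $r\le5k$ vertices. By (b), the time needed to cover it from its first hub is dominated by a sum $\Sigma$ of independent exponentials with rates $c_1\min\{i,r-i\}$, for $1\le i<r$, where $c_1>0$ is an absolute constant. We have
$$\mathbb Ee^{c_1\Sigma/2}=\prod_{i=1}^{r-1}\Big(1-\frac1{2\min\{i,r-i\}}\Big)^{-1}=n^{O(1)}.$$
So the maximum of these covering times over all positions has expectation $O(\log n)$.

The passage time across a diamond is dominated by the minimum of $L^2$ independent sums of two exponentials of rate $1/2$. This minimum has mean $O(1/L)$, as computed in [AMP, §4]. The $L$ diamonds therefore contribute $O(1)$ in total, and the expected weighted diameter is $O(\log n)$. ∎

In particular, the algorithm sends at most $M+1$ messages in expectation under each of these distributions. In the next two subsections, the rumour is fixed to either of its two values.

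### 5.2 Few ordinary links are used

**Lemma 9.** Under $\mathcal D_e$, the expected number of used ordinary links is $O(n\delta\log n)$.

*Proof.* Split the spare clients of each position $j$ into two fixed groups of size $k$, assigned to types $j-1$ and $j$. Let $s_j$ be the number of ordinary links of type $j$. *Gadget $j$* consists of the hubs of positions $j$ and $j+1$, the two groups assigned to type $j$, and the endpoints of these $s_j$ links.

Fix $j$. Condition on the algorithm's coins, the positions of all links, and the set $V$ of IDs in gadget $j$. The case $s_j>3k/4$ contributes $o(1)$ in total, so assume $s_j\le3k/4$.

Let $\Lambda$ consist of the partition of $V$ into its four classes, the IDs of all vertices other than the gadget's clients, and all edges not incident to those clients. Given $\Lambda$, the IDs within each class of clients are uniformly permuted. So the links form a uniformly random matching of size $s_j$ between these classes. We are exactly in the setting of §4.1 and §4.4, with $s=s_j$ and $m=k+s_j$.

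By Lemma 7 and Theorem 5, the conditional expected number of used links in this gadget is
$$O\big(k\,(T_j^2/k)^{1/3}\log n\big),\qquad T_j=B(1+M_V/k).$$
Every vertex lies in at most two gadgets, and every message has two ends. Hence the average of $\mathbb ET_j$ over $j$ is $O(T)$. Summing over $j$ and using concavity of $t\mapsto t^{2/3}$ proves the lemma. ∎

### 5.3 Planted links look ordinary

**Lemma 10.** Under $\mathcal D$, each planted link $e$ is used with probability $O(\tau^3B\delta\log n)$.

*Proof.* We start with $\mathcal D_e$, which has $K'=K-2L+1=\Theta(n)$ ordinary links. Let $\omega$ consist of the algorithm's coins, all IDs, and, for each client and each $i\le k$, the bit saying whether that client is adjacent to the $i$th hub of its position. This is independent of the positions of the links.

Give Alice the odd positions and the middle vertices of the diamonds. Give Bob the even positions. For fixed $\omega$, the inputs of Alice's nodes depend only on the odd positions $(x_f)_f$ of the links. The inputs of Bob's nodes depend only on $(y_f)_f$. This is because a link endpoint knows its partner's ID but not its partner's position.

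Let $\Gamma$ be the list of messages between the two sides. For fixed $\omega$, it is the transcript of a deterministic two-party protocol. So the set of inputs $((x_f),(y_f))$ giving any particular value of $\Gamma$ is a product set.

The edges between the sides are the links and at most $L^3+1$ diamond edges. Each carries at most $2\tau$ messages. We have $n\delta\ge n^{2/3}\ge L^3$. So Lemma 9 gives
$$H(\Gamma)=O(\tau B\,n\delta\log n).$$

Generate the type of each ordinary link $f$ as $d_f-\xi_f$, where $d_f\in\mathbb Z_L$ and $\xi_f\in\{0,1\}$ are uniform and all independent. Given $d_f$, one endpoint of $f$ is fixed at position $d_f$, and $\xi_f$ determines the position of the other. Write $d=(d_f)_f$. Independence of the $\xi_f$ and symmetry among the ordinary links give
$$\eta:=I(\Gamma;\xi_e\mid\omega,d)\le H(\Gamma)/K'=O(\tau B\delta\log n).\tag{14}$$

For any odd $x$ and even $y$, let $P_{xy}$ be the law of $(\omega,(d_f)_{f\ne e},\Gamma)$ when $e$ is placed at $(x,y)$. Given $\omega$ and $(d_f)_{f\neq e}$, the remaining inputs of Alice and Bob are independent. Together with the product property of $\Gamma$, this gives a pointwise factorisation
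$$P_{xy}=\alpha_x\gamma_y$$
with nonnegative functions $\alpha_x$ and $\gamma_y$.

Let $\psi_{xy}=\sqrt{P_{xy}}$, a unit vector in $\ell^2$. Write $P_j$ and $\psi_j$ when $(x,y)$ has type $j$.

Given $d_e=j$, the information in (14) is the average divergence of $P_{j-1}$ and $P_j$ from their equal mixture. The standard bound $\mathrm{KL}(P\|Q)\ge\|\sqrt P-\sqrt Q\|^2$ and the triangle inequality show that it is at least $\|\psi_j-\psi_{j-1}\|^2/4$. So $\sum_j\|\psi_j-\psi_{j-1}\|^2\le4L\eta$. By Cauchy–Schwarz,
$$\Delta:=\max_{i,j}\|\psi_i-\psi_j\|\le2L\sqrt\eta.\tag{15}$$

Now let $(x,y)$ be the planted placement of $e$. Put $x'=y+1$ and $y'=x+1$, so that $(x,y')$ and $(x',y)$ both join consecutive positions. By the AM–GM inequality,
$$\langle\psi_{xy},\psi_{xy'}\rangle+\langle\psi_{x'y},\psi_{x'y'}\rangle=\sum(\alpha_x+\alpha_{x'})\sqrt{\gamma_y\gamma_{y'}}\ge2\langle\psi_{xy'},\psi_{x'y}\rangle .$$
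The second term on the left is at most $1$. Therefore
$$\|\psi_{xy}-\psi_{xy'}\|^2\le2\|\psi_{xy'}-\psi_{x'y}\|^2\le2\Delta^2.$$
Hence $\|\psi_{xy}-\psi_j\|\le3\Delta$ for every $j$.

The event $E$ that $e$ is used is determined by $(\omega,\Gamma)$. By Lemma 9 and symmetry among the ordinary links, some $j$ has $P_j(E)=O(\delta\log n)$. Restricting the vectors to $E$ gives
$$\sqrt{P_{xy}(E)}\le\sqrt{P_j(E)}+3\Delta.$$
By (14) and (15), $P_{xy}(E)=O(\tau^3B\delta\log n)$. This is the probability that $e$ is used under $\mathcal D$. ∎

### 5.4 Proof of Theorem 1

Draw a graph from $\mathcal D$. Run the algorithm twice with the same coins, once for each value of the rumour. By Lemma 8, both runs succeed with probability at least $1/3-o(1)$.

Suppose that neither run uses a planted link. By induction on $r$, any node at distance greater than $r$ from the source in the graph without planted links has the same history in both runs through round $r$. In that graph, the nodes of position $\tau+1$ are at distance greater than $\tau$ from the source. They give the same output in both runs, so one run fails.

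Thus, with probability at least $1/3-o(1)$, some planted link is used in one of the two runs. There are $2L=O(\tau)$ planted links, so Lemma 10 gives
$$\tau^4B\,\delta\log n=\Omega(1).$$
Cube this, and substitute $\delta^3=B^2(1+M/n)^2/k$ and $k=\Theta(n/\tau)$. We obtain
$$\tau^{13}B^5\,(1+M/n)^2\log^3n=\Omega(n),$$
which is the assertion of Theorem 1. ∎
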